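\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}

\title{\bf Formal and holomorphic equivalence of codimension two submanifolds near a symmetric CR singular point}
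\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the real analytic submanifolds of $\C^{n+1}$ given near $0$ by $w=|z|^2+O(|z|^3)$. We prove that their formal and holomorphic classifications coincide if and only if $n\le 2$. In every dimension, they coincide for the submanifolds that can be formally flattened. For the others, we determine exactly which leading non-flat terms force them to coincide: those whose stabilizer in $\mathfrak u(n)$ is abelian. The case $n=1$ and the case of the quadric $w=|z|^2$ are due to Moser and to Huang and Yin.
\end{abstract}

\section{Introduction}

A point of a real submanifold of $\C^{n+1}$ is CR singular if the dimension of the complex tangent space is not constant near it. The study of such points began with Bishop \cite{Bis}. A basic question is whether two real analytic germs that are formally equivalent must be holomorphically equivalent. The answer is positive at points in general position, by Baouendi--Rothschild--Zaitsev \cite{BRZ}. It is negative at hyperbolic CR singular points in $\C^2$, by Moser--Webster \cite{MW} and Gong \cite{Gon}, and for non-minimal hypersurfaces, by Kossovskiy--Shafikov \cite{KS}. See \cite{GS} for a recent survey.

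This paper concerns the germs at $0$ of real analytic submanifolds
\begin{equation}\label{M}
M:\quad w=\rho(z,\bar z)=|z|^2+E(z,\bar z),\qquad E=O(|z|^3),\qquad (z,w)\in\C^n\times\C .
\end{equation}
If $M$ is formally equivalent to the quadric $M_\infty: w=|z|^2$, then it is holomorphically equivalent to $M_\infty$. This was proved by Moser \cite{Mos} for $n=1$ and by Huang--Yin \cite{HY1} for $n\ge2$. For $n=1$, Huang--Yin \cite{HY2} proved that in all other formal classes every formal equivalence converges. For $n\ge2$, Burcea \cite{Bur1} found a formal normal form under a non-degeneracy condition, and his preprints \cite{Bur2} concern equivalence to certain other models. The flattening problem was treated by Huang--Yin \cite{HY3} and Fang--Huang \cite{FH}. We answer the question for the whole class (\ref{M}).

\begin{theorem}\label{T1}
If $n\le2$, any two formally equivalent real analytic submanifolds of the form (\ref{M}) are holomorphically equivalent. This fails for every $n\ge3$: for any $k$, there is a one-parameter family of real analytic submanifolds $w=|z|^2+O(|z|^k)$ which are all formally equivalent, and no two of which are holomorphically equivalent.
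\end{theorem}

Theorem \ref{T1} follows from two more precise results. One says that $M$ can be formally (holomorphically) flattened if a formal (holomorphic) change of coordinates maps it into $\Im w=0$.

\begin{theorem}\label{T2}
Let $n\ge2$, let $M,M'$ be as in (\ref{M}), and suppose that $M$ can be formally flattened. Then every formal equivalence from $M$ to $M'$ agrees, to any prescribed order, with a holomorphic equivalence from $M$ to $M'$.
\end{theorem}

The main theorem of \cite{HY1} is the case $M'=M_\infty$. The given formal map need not converge, since $M_\infty$ has divergent automorphisms.

Let $S$ be the unit sphere of $\C^n$. Call a function $\phi\not\equiv0$ on $S$ \emph{reduced} if it is the restriction of a real homogeneous polynomial and is orthogonal in $L^2(S)$ to all holomorphic polynomials. We say that $M$ has \emph{leading term} $\phi$ if $\phi$ is reduced and, in some holomorphic coordinates in which (\ref{M}) holds,
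\begin{equation}\label{lead}
\Im\rho=|z|^l\phi(z/|z|)+O(|z|^{l+1})\qquad\text{for some } l\ge3 .
\end{equation}
Every $M$ that cannot be formally flattened has a leading term (Lemma \ref{dich}). Let $\fs(\phi)\subset\mathfrak u(n)$ be the Lie algebra of the stabilizer of $\phi$ in $U(n)$.

\begin{theorem}\label{T3}
Let $n\ge2$ and let $\phi$ be reduced.

\noindent{\rm (I)} If $\fs(\phi)$ is abelian, $M,M'$ are as in (\ref{M}), and $M$ has leading term $\phi$, then every formal equivalence from $M$ to $M'$ converges.

\noindent{\rm (II)} If $\fs(\phi)$ is not abelian, then for any $k$ there are real analytic submanifolds $M_c: w=|z|^2+O(|z|^k)$, $2<c<3$, with leading term $\phi$, which are all formally equivalent, and no two of which are holomorphically equivalent.
\end{theorem}

We do not use the rapid iteration of \cite{Mos,HY1}. In \S2 we blow up the singular point, with a scaling familiar from \cite{HK,HY2}, and obtain an analytic family of CR manifolds. In \S3 we compute the symmetries of its limit. In \S4 we approximate equivalences of families by combining Segre chains with Artin's theorem; this method is taken from \cite{BER1,BRZ}. The main difficulty is to return to $\C^{n+1}$. In the flat case, poles along $w=0$ must be excluded (\S5). In the non-flat case, one meets a singular differential equation (\S6), which is Fuchsian when $\fs(\phi)$ is abelian. The idea of obtaining inequivalent manifolds from an irregular singularity is due to Kossovskiy--Shafikov \cite{KS}. For singular differential equations in the convergence problem for hypersurfaces, see also \cite{KLS}.

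\section{Blowing up the CR singular point}

From now on $n\ge2$. We write $a\cdot b=\sum a_jb_j$ and treat conjugate variables as independent. The variables $z,w$ have weights $1,2$. A holomorphic vector field is called tangent to a real submanifold if its real part is. A matrix $A$ is identified with the field $Az\cdot\p_z$.

Let $Q=\{Z\cdot\bar Z=1\}\subset\C^{2n}$ be the complexification of $S$. The polynomials on $Q$ form the direct sum of the spaces $\cH^{a,b}$ of harmonic polynomials of bidegree $(a,b)$. These are pairwise inequivalent irreducible $U(n)$-modules \cite[Ch.~12]{Rud}. Components of top degree multiply as in $\C[Z,\bar Z]/(Z\cdot\bar Z)$, which is an integral domain. A reduced function has components only with $a,b\ge1$.

\begin{lemma}\label{dich}
If $M$ can be formally flattened, then $\rho$ is real in suitable holomorphic coordinates in which (\ref{M}) holds. Otherwise $M$ has a leading term.
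\end{lemma}

\begin{proof}[Proof of Lemma \ref{dich}]
The analytic fields $\rho_{\bar z_b}\p_{\bar z_a}-\rho_{\bar z_a}\p_{\bar z_b}$ span $T^{0,1}M$ away from $0$. If $M$ can be formally flattened, they and their conjugates annihilate a non-constant formal series. The determinant of any $2n$ elements of the Lie algebra they generate then vanishes formally, hence identically. So all CR points near $0$ are non-minimal. By \cite{HY3}, a real analytic submanifold (\ref{M}) with this property can be holomorphically flattened. Thus some holomorphic $G$ with $G(0)=0$, $dG(0)\ne0$ is real on $M$. Necessarily $G=cw+O_{wt}(3)$ with $c\in\R\setminus\{0\}$, and we use the coordinates $(z,G/c)$.

For the second statement, write the lowest homogeneous part of $\Im\rho$ as a sum of terms $|z|^{2j}h$ with $h\in\cH^{a,b}$. The terms with $ab=0$ add up to $\Im g(z,|z|^2)$ for a weighted homogeneous polynomial $g$, and $w\mapsto w-g$ removes them. If anything is left, we have (\ref{lead}). If not, the order of $\Im\rho$ has increased and we repeat. If (\ref{lead}) is never reached, this process flattens $M$ formally.
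\end{proof}

Let $H=(F,G)$ be a formal equivalence from $M$ to $M'$. Comparing terms of degree at most two gives
\begin{equation}\label{lin}
F=\beta Uz+O_{wt}(2),\qquad G=\beta^2w+O_{wt}(3),\qquad \beta>0,\quad U\in U(n).
\end{equation}
Maps of this form preserve the class (\ref{M}). Replacing $M'$ by its preimage under a Taylor polynomial of $H$, we may assume that $H$ agrees with the identity to as high an order as we wish. Put
\[
z=sZ,\qquad w=s^2 .
\]
Then $H$ lifts to $s'=\sqrt{G(sZ,s^2)}$, $Z'=F(sZ,s^2)/s'$. These are formal series in $s$ with coefficients polynomial in $Z$, and they agree with $s,Z$ to high order in $s$.

\emph{If $(Z',s')$ converges near one point $(Z_0,0)$, then $H$ converges.} Indeed, the coefficient of $s^j$ in $H(sZ,s^2)$ is then a polynomial of degree at most $j$, bounded by $C^j$ on a fixed ball. Its coefficients, which are those of $H$ of weight $j$, are therefore bounded by $C_1^j$.

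We now attach to $M$ a family $N_\e=\{r(x,\bar x,\e)=0\}$, with $\e$ real, and a point $p\in N_0$. Primes denote the same objects for $M'$.

\medskip
\noindent{\bf The flat case.} Suppose $\rho,\rho'$ are real. Since $G(z,\rho)$ is real, and a holomorphic polynomial that is real on $S$ is constant, induction on the weight shows that $G\in\R[[w]]$. In particular, the reduction above keeps $\rho'$ real. Put
\[
x=Z,\qquad \e=s,\qquad r=\e^{-2}\rho(\e Z,\e\bar Z)-1,\qquad p=(1,0,\dots,0).
\]
Here $N_0=S$. The lift of $H$ commutes with $\iota(Z,s)=(-Z,-s)$.

\medskip
\noindent{\bf The non-flat case.} Suppose (\ref{lead}) holds, and put $m=l-1\ge2$. Write $s=u(1+i\theta)$ with $u,\theta$ real, and divide $w=\rho$ by $u^2$. Solving the imaginary part for $\theta$ and inserting the result in the real part gives the equivalent equations
\begin{equation}\label{N}
|Z|^2=1+u\psi(Z,\bar Z,u),\qquad \Im s=u^m\varphi(Z,\bar Z,u).
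\end{equation}
On $S$ we have $\varphi(\cdot,0)=\phi/2$. We rename this function $\phi$, which does not change $\fs=\fs(\phi)$. Now put $s=\e+\e^mt$ and $x=(Z,t)$, so that $u=\e+\e^m\Re t$, and let $r=(r_1,r_2)$ with
\begin{equation}\label{r}
r_1=|Z|^2-1-u\psi(Z,\bar Z,u),\qquad
r_2=\Im t-(1+\e^{m-1}\Re t)^m\varphi(Z,\bar Z,u).
\end{equation}
Thus
\[
N_0=N_0'=\{|Z|^2=1,\ \Im t=\phi(Z,\bar Z)\}.
\]
As $\phi$ has mean zero, we can choose $p=(Z_0,0)\in N_0$. The lift of $H$ becomes $(Z,t,\e)\mapsto(Z',\,t+\e^{-m}(s'-s),\,\e)$.

\medskip
In both cases, $r$ is a series in $\e$ with polynomial coefficients, and it is holomorphic near every point $(x,\bar x,0)$. At $\e=0$ it defines a connected algebraic manifold, along which $\p_xr$ and $\p_{\bar x}r$ have full rank. Induction on the power of $\e$ gives two consequences. First, $\e$ is not a zero divisor modulo the ideal $(r)$. Second, for a series with polynomial coefficients, membership in $(r)$ or in $(r,\e^j)$ can be tested near $(p,\bar p)$.

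An \emph{equivalence of families} is a map $(x,\e)\mapsto(h(x,\e),\gamma(\e))$ with
\begin{equation}\label{eqv}
r'(h,\bar h,\gamma)\in(r).
\end{equation}
Here $h=x+\sum_{j\ge1}\e^jh_j(x)$ is a formal series whose coefficients are holomorphic germs at $p$, and $\gamma=\e+O(\e^2)$ is a real formal series. In the non-flat case we require $\gamma=\e$. The lift of $H$ satisfies (\ref{eqv}) after multiplication by a power of $\e$. It is therefore an equivalence of families, which we denote by $\bH$.

In the non-flat case, let $\fg$ be the set of formal series $X=\sum_{j\ge0}\e^jX_j$, with $X_j$ germs at $p$ of holomorphic vector fields in $x$, such that $X+\bar X$ preserves $(r)$. It is a Lie algebra over $\R[[\e]]$, and $\e X\in\fg$ implies $X\in\fg$.

\section{Infinitesimal automorphisms of the limit manifold}

Recall from \cite{CM} that the germs of holomorphic fields $f\cdot\p_Z$ tangent to $S$ are given by
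\begin{equation}\label{su}
f=v+AZ-(\bar v\cdot Z)Z,\qquad v\in\C^n,\quad A\in\mathfrak u(n).
\end{equation}

\begin{lemma}\label{sph}
Let $f$ and $g$ be holomorphic germs at a point of $S$, with values in $\C^n$ and $\C$. If $\Re(f\cdot\bar Z)$ agrees on $S$ with a polynomial, then $f$ is a polynomial. If $\Im g$ does, then $g$ is a polynomial.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{sph}]
Consider the germs $f\cdot\p_Z$ for which $\Re(f\cdot\bar Z)|_S$ is a polynomial of degree at most $d$. By (\ref{su}) they form a finite dimensional space, and it is invariant under brackets with $\mathfrak u(n)$. The complex span of their components is thus a finite dimensional $\mathfrak{sl}_n(\C)$-module of germs of functions. It is generated by highest weight vectors. Such a vector is killed by $Z_1\p_{Z_j}$ for $j\ge2$, and is an eigenvector of $Z_1\p_{Z_1}-Z_2\p_{Z_2}$ with an integer eigenvalue $k\ge0$. It is therefore a multiple of $Z_1^k$. This proves the first claim. Applying it to $f=-igZ$ shows that $Z_1g$ and $Z_2g$ are polynomials, hence so is $g$.
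\end{proof}

In the non-flat case, for a germ $X=f\cdot\p_Z+g\p_t$ at $p$, put
\[
\cL X=\big(\Re(f\cdot\bar Z),\ \Im g-2\Re(f\cdot\phi_Z)\big)\big|_{N_0}.
\]
The next statement does not depend on the polynomial extension of $\phi$ used here. We take the harmonic one, $\phi=\sum\phi_{a,b}$ with $\phi_{a,b}\in\cH^{a,b}$.

\begin{proposition}\label{model}
The manifold $N_0$ is of finite type at $p$, and $\ker\cL=\fs\oplus\R\p_t$. If $\cL X$ is a polynomial in $(Z,\bar Z,\Re t)$, then $X$ is a polynomial.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{model}]
\emph{Step 1: finite type.} The local CR orbit of $p$ projects submersively to $S$. If it were not open in $N_0$, it would be a graph $t=g(Z)$ over a piece of $S$, with $g$ real analytic and CR. Then $g$ extends holomorphically and $\Im g=\phi$. By Lemma \ref{sph}, $g$ is a polynomial, which is impossible for reduced $\phi$.

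Since $S$ is Levi non-degenerate, $N_0$ is also $1$-nondegenerate. At a finitely nondegenerate point of finite type of a real analytic generic submanifold, the germs of tangent holomorphic fields form a finite dimensional space \cite[Ch.~XII]{BER1}. So $\dim\ker\cL<\infty$.

\emph{Step 2: $\ad\p_t$ is nilpotent on $\ker\cL$.} Suppose it has an eigenvalue $\lambda\ne0$. An eigenvector in $\ker\cL\otimes\C$ is a field
\[
e^{\lambda t}\big(f(Z)\cdot\p_Z+g(Z)\p_t\big)+e^{\lambda\bar t}\big(\tilde f(\bar Z)\cdot\p_{\bar Z}+\tilde g(\bar Z)\p_{\bar t}\big)
\]
tangent to $\{Z\cdot\bar Z=1,\ t-\bar t=2i\phi\}$. With $\mu=2i\lambda$, we get on an open piece of $Q$
\begin{equation}\label{exp}
e^{\mu\phi}f(Z)\cdot\bar Z=-Z\cdot\tilde f(\bar Z).
\end{equation}

Assume, say, that $Z_1\ne0$ there, and use $Z,\bar Z_2,\dots,\bar Z_n$ as coordinates. For a polynomial in $\bar Z_2,\dots,\bar Z_n$ with coefficients holomorphic in $Z$, let $\delta$ denote its degree. As $\phi$ is real and not constant, some $L=\bar Z_j\p_{Z_k}-\bar Z_k\p_{Z_j}$ has $L\phi\ne0$. The field $L$ raises $\delta$ by at most one and maps $\cH^{a,b}$ into $\cH^{a-1,b+1}$. The polynomials with $\delta\le1$ are those that are affine on the fibers of $(Z,\bar Z)\mapsto Z$. They form a $U(n)$-module which contains no $Z_1^a\bar Z_2^b$ with $b\ge2$, so they have no components with $b\ge2$. Hence $e:=\delta(L\phi)\ge2$.

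If $\chi\ne0$ has finite degree $\delta(\chi)$, then
\[
e^{-\mu\phi}L^2(e^{\mu\phi}\chi)=\mu^2(L\phi)^2\chi+\mu(L^2\phi)\chi+2\mu(L\phi)(L\chi)+L^2\chi\ne0,
\]
because the first term has degree $\delta(\chi)+2e$ and the others have degree at most $\delta(\chi)+e+1$. But $L^2$ kills the right side of (\ref{exp}). So $f\cdot\bar Z=0$ on $Q$, which gives $f=0$ and $\tilde f=0$. The remaining tangency condition is $e^{\mu\phi}g(Z)=\tilde g(\bar Z)$, and the same argument gives $g=\tilde g=0$. This is a contradiction.

\emph{Step 3: polynomial solutions.} If $\cL X$ is a polynomial, then $(\ad\p_t)^jX\in\ker\cL$ for large $j$. By Step 2, $X=\sum_{j\le k}t^jX_j$ with $X_j$ independent of $t$. The coefficient of $(\Re t)^k$ shows that $\cL X_k$ is a polynomial. The two parts of Lemma \ref{sph}, used in turn, show that $X_k$ is a polynomial. We subtract $t^kX_k$ and repeat.

\emph{Step 4: the elements $f(Z)\cdot\p_Z+(g(Z)+ct)\p_t$ of $\ker\cL$, with $c\in\R$.} Here $f$ has the form (\ref{su}), and $V=f\cdot\p_Z+\bar f\cdot\p_{\bar Z}$ satisfies
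\[
V\phi=c\phi+\Im g\quad\text{on }S .
\]
Among the nonzero $\phi_{a,b}$ of highest total degree, take the one with largest $a$. The $\cH^{a+1,b}$ component of $V\phi$ is $-a(\bar v\cdot Z)\phi_{a,b}$ modulo $Z\cdot\bar Z$. The right side has no such component, so $v=0$. Now $V$ preserves each $\cH^{a,b}$, so $\Im g=0$ and $V\phi=c\phi$. Since $\int_S\phi\,V\phi=0$, we get $c=0$. Thus our element lies in $\fs\oplus\R\p_t$.

\emph{Step 5: no element of $\ker\cL$ depends on $t$.} Otherwise, differentiating in $t$ gives one of degree exactly one in $t$. By Step 4 it has the form $t(AZ\cdot\p_Z+c\p_t)+f(Z)\cdot\p_Z+g(Z)\p_t$, with $c\in\R$ and $0\ne A\in\fs$. On $S$ we then have
\begin{equation}\label{two}
\Re(f\cdot\bar Z)=-\phi\,(iAZ\cdot\bar Z),\qquad
\Im g+c\phi=2\Re\big((f+i\phi AZ)\cdot\phi_Z\big).
\end{equation}
All components of $\Re(f\cdot\bar Z)$ have $\min(a,b)\le1$. If $A$ were not scalar, the top degree part of $\phi\,(iAZ\cdot\bar Z)$ would be nonzero and have $a,b\ge2$. So $A=i\alpha I$ with $\alpha\in\R\setminus\{0\}$. As $A\in\fs$, the components of $\phi$ have $a=b$, and the first equation gives $\phi=BZ\cdot\bar Z\in\cH^{1,1}$. Then $f-\alpha BZ$ has the form (\ref{su}), so $\deg f\le2$. The second equation in (\ref{two}) becomes
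\[
2\alpha\phi^2=2\Re(f\cdot\phi_Z)-c\phi-\Im g .
\]
The left side has a nonzero $\cH^{2,2}$ component and the right side has none, a contradiction.
\end{proof}

\begin{corollary}\label{poly}
Equivalences of families and elements of $\fg$ have polynomial coefficients.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{poly}]
Suppose $h_1,\dots,h_{j-1}$ are polynomials, and let $h^*=x+\sum_{1\le i<j}\e^ih_i$. Then $r'(h^*,\bar h^*,\gamma)\equiv\e^jP$ modulo $(r,\e^{j+1})$, with $P$ a polynomial. By (\ref{eqv}), $2\Re(h_j\cdot\p_xr)=-P$ on $N_0$. By Lemma \ref{sph} or Proposition \ref{model}, $h_j$ is a polynomial. The same induction applies to $\fg$.
\end{proof}

\section{Approximation of equivalences of families}

All jets below are taken in $x$, with $\e$ as a parameter.

\begin{lemma}\label{par}
Let $q=p$ or, in the flat case, $q=\pm p$. There are an integer $\kappa$ and holomorphic germs $\Psi_q(x,\e,\gamma,\Lambda)$ at $(q,0,0,j^\kappa_p\mathrm{id})$ such that every equivalence of families satisfies
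\[
h(x,\e)=\Psi_q\big(x,\e,\gamma(\e),j^\kappa_ph\big)\qquad\text{for $x$ near $q$.}
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{par}]
Write $\xi$ for $\bar x$. By Corollary \ref{poly}, (\ref{eqv}) holds near every point of $\{r(x,\xi,0)=0\}$. Near such a point choose a basis $L_1,\dots,L_{n-1}$ of the holomorphic fields in the $\xi$-directions that kill $r$. Apply them to the first component of (\ref{eqv}). Together with (\ref{eqv}), this gives as many equations for $h(x)$ as it has components. At $\e=0$ their Jacobian in $h(x)$ is invertible: the vectors $\bar Z,L_1\bar Z,\dots,L_{n-1}\bar Z$ are independent and, in the non-flat case, $\p_tr_2\ne0$. We solve by the implicit function theorem and differentiate along $\{r=0\}$ with $\e$ fixed. This gives
\begin{equation}\label{refl}
j^k_xh=\Phi_k\big(x,\xi,\e,\gamma,j^{k+1}_\xi\bar h\big)\qquad\text{on } r(x,\xi,\e)=0,
\end{equation}
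with $\Phi_k$ holomorphic and independent of $(h,\gamma)$. The conjugate identities hold as well.

It now suffices to find a chain $x_0=p,\ \xi_1,\ x_2,\dots,\xi_{\kappa-1},\ x_\kappa=x$, holomorphic in $(x,\e)$ near $(q,0)$, with $r(x_{j\pm1},\xi_j,\e)=0$. Composing (\ref{refl}) and its conjugate along the chain then gives $\Psi_q$.

In the flat case, $r=x\cdot\xi-1+O(\e)$ and $q=\pm e_1$, where $e_j$ is the standard basis. Take $\kappa=4$ and $x_2=e_2$. The implicit function theorem provides $\xi_1$ near $e_2+e_1$ and $\xi_3$ near $e_2\pm e_1$.

In the non-flat case, we use the following result \cite{BER2}: at a point $p$ of finite type, an iterated Segre map of sufficiently high even order is a submersion at points, arbitrarily close to the origin, which it sends to $p$. This map is the endpoint map of the chains starting at $p$, and it depends holomorphically on $\e$. A local right inverse gives the chain, inside any given neighborhood of $p$.
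\end{proof}

\begin{proposition}\label{art}
For every $k$ there is a convergent equivalence of families $\bK$ with $\bK\equiv\bH$ modulo $\e^k$. In the flat case, $\bK$ can be chosen to commute with $\iota$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{art}]
We impose the following conditions on series $y(\e)=(\gamma(\e),\Lambda(\e))$. The map $h=\Psi_p(x,\e,y(\e))$ must satisfy (\ref{eqv}) and $j_p^\kappa h=\Lambda$. In the non-flat case we add $\gamma=\e$. In the flat case we add
\begin{equation}\label{odd}
\gamma(-\e)=-\gamma(\e),\qquad \Psi_{-p}(-x,-\e,y(-\e))=-\Psi_p(x,\e,y(\e)).
\end{equation}
Taking Taylor coefficients in $x$, or in local coordinates on the fibers of $\{r=0\}$, turns these conditions into real analytic equations in $\e,y(\e),y(-\e)$. Write $y=y_0(\e^2)+\e y_1(\e^2)$ and separate even and odd parts. We obtain real analytic equations in $\e^2,y_0,y_1$, and by Noetherianity finitely many suffice. By Lemma \ref{par}, $\bH$ gives a formal solution.

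Artin's theorem \cite{Art} states that a formal solution of a system of analytic equations agrees to any given order with a convergent solution. Such a solution defines $\bK$. In the flat case, Lemma \ref{par} applied to $\bK$ shows that it is given by $\Psi_{-p}$ near $-p$. So (\ref{odd}) says that $\bK$ commutes with $\iota$.
\end{proof}

\begin{lemma}\label{linear}
In the non-flat case the following hold.

\noindent{\rm (a)} The module $\fg$ has a finite $\R[[\e]]$-basis of convergent fields, in which convergent elements have convergent coordinates.

\noindent{\rm (b)} Let $\Omega$ be a small ball about $p$. For all small real $\e$, the holomorphic fields on $\Omega$ tangent to $N_\e$ form a space of real dimension at most $\dim\fs+1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{linear}]
Take $M'=M$. For $X\in\fg$, apply Lemma \ref{par} to $\exp(c\e X)$, $c\in\R$, and differentiate at $c=0$. We get $X=\Gamma(x,\e)j_p^\kappa X$, where $\Gamma=\p_\Lambda\Psi_p(x,\e,\e,j^\kappa_p\mathrm{id})$. If the chain is chosen close enough to $p$, the same argument applies to the flow of a field as in (b) and gives the same formula near $p$.

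Consider the conditions that $\Gamma\Lambda$ be tangent to $N_\e$ and have jet $\Lambda$ at $p$. They form a system of real linear equations in $\Lambda$, with coefficients analytic in $\e$ on a common interval. Its rank at small $\e$ is at least its rank at $0$, so Proposition \ref{model} gives (b). By the Smith normal form, its kernel over $\R\{\e\}$ is a direct summand and generates its kernel over $\R[[\e]]$. This gives (a).
\end{proof}

\section{Proof of Theorem \ref{T2}}

In this section $\rho$ is real. In the coordinates $(z,w)$, the map $\bK$ could a priori contain negative powers of $w$. We show that it does not when $k$ is large.

Let $\mathcal R$ be the ring of series $\sum_{j\ge j_0}a_j$, where $a_j\in\C[z,\bar z,|z|^{-2}]$ is homogeneous of degree $j$. We write $O(j)$ for a series starting in degree at least $j$. Note that $\rho$ is invertible in $\mathcal R$. The change of variables $(z,\bar z)\mapsto(z,\eta)$, with $\eta=\rho_z=\bar z+O(2)$, preserves $\mathcal R$, the orders, and the subring of power series. Write $\rho=\varrho(z,\eta)$ and put
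\[
J=\eta\cdot\varrho_\eta=z\cdot\eta+O(3),\qquad L_{ab}=\varrho_{\eta_b}\p_{\eta_a}-\varrho_{\eta_a}\p_{\eta_b}.
\]
The fields $L_{ab}$ kill $z$ and $\varrho$, and they do not lower orders.

\begin{lemma}\label{J}
If $\rho(0,\bar z)\not\equiv0$, then some $L_{ab}J$ is not divisible by $J$ in $\C[[z,\eta]]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{J}]
Suppose all are divisible; the quotients then converge. Fix a small $z\ne0$, so that $\nu(z)=\varrho_\eta(z,0)=z+O(2)$ is nonzero. Near $\eta=0$, the set $\{J(z,\cdot)=0\}$ is a smooth hypersurface through $0$ to which all $L_{ab}$ are tangent. It is therefore a level set of $\varrho(z,\cdot)$. As $J=0$ on it, the Euler field $\eta\cdot\p_\eta$ is tangent to it, so it is the hyperplane $\nu(z)\cdot\eta=0$. By analytic continuation, $\varrho(z,\eta)=\varrho(z,0)$ for all $\eta$ in a fixed ball with $\nu(z)\cdot\eta=0$.

Since $n\ge2$ and $\nu$ is a local biholomorphism, for each $\eta$ there are nonzero $z\to0$ with $\nu(z)\cdot\eta=0$. Hence $\varrho(0,\eta)\equiv0$, that is, $\rho(0,\bar z)\equiv0$.
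\end{proof}

\begin{proposition}\label{nopole}
There is an integer $j_0\ge1$, depending only on $\rho$, with the following property. Let $f=\sum_{j\ge j_0}f^{(j)}$, where $f^{(j)}\in\C[z,w,w^{-1}]^n$ is homogeneous of weight $j$. Let $g\in w\R[[w]]$, and suppose that
\begin{equation}\label{tan}
f(z,\rho)\cdot\rho_z+\bar f(\bar z,\rho)\cdot\rho_{\bar z}=g(\rho)\qquad\text{in }\mathcal R .
\end{equation}
Then $f$ contains no negative powers of $w$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{nopole}]
If $\rho(0,\bar z)\equiv0$, put $c=0$. Otherwise choose $L=L_{ab}$ by Lemma \ref{J}, and let $c<\infty$ be the order of $LJ$ in the local ring $\C[[z,\eta]]/(J)$. Put $j_0=3c+1$.

Write $f=f_++f_-$, where $f_-$ consists of the terms with negative powers of $w$. Suppose $f_-\ne0$, and let $j\ge j_0$ be its lowest weight. By (\ref{tan}),
\begin{equation}\label{R}
f_-(z,\rho)\cdot\rho_z+\bar f_-(\bar z,\rho)\cdot\rho_{\bar z}=R,\qquad
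R:=g(\rho)-f_+(z,\rho)\cdot\rho_z-\bar f_+(\bar z,\rho)\cdot\rho_{\bar z},
\end{equation}
and $R$ is a power series.

We first separate the two summands on the left. The \emph{charge} of a bihomogeneous term is its degree in $z$ minus its degree in $\bar z$. A monomial $z^\alpha w^{-i}$ of $f_-$ has $|\alpha|\ge j+2$. In $\rho^{-i}=|z|^{-2i}(1+E/|z|^2)^{-i}$, a term of $E/|z|^2$ of degree $e\ge1$ has charge at least $-e-2\ge-3e$. A term of $\rho_z$ of degree $1+e$ has charge at least $-1-e$. So all terms of $f_-(z,\rho)\cdot\rho_z$ of degree at most $j+1+c$ have charge at least $j+1-3c>0$. Their conjugates have negative charge. Hence
\begin{equation}\label{sep}
f_-(z,\rho)\cdot\rho_z=R_++O(j+2+c)
\end{equation}
for a polynomial $R_+$.

In particular $f_-^{(j)}(z,|z|^2)\cdot\bar z$ is a polynomial. Its terms have degree at most $0$ in $\bar z$, so it is a holomorphic polynomial $P(z)$, homogeneous of degree $j+1$. For fixed $z\ne0$ and $w\ne0$, the vectors $\bar z$ with $z\cdot\bar z=w$ span $\C^n$. It follows that $f_-^{(j)}=P(z)z/w$, and so $P\ne0$.

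Suppose $\rho(0,\bar z)\equiv0$. As $\rho$ is real, $\rho$ and $\rho_z$ vanish at $\bar z=0$. The definition of $R$ then gives $R(z,0)=0$. But the first equation in (\ref{R}) gives $R(z,0)=P(z)+O(j+2)$, a contradiction.

Suppose $\rho(0,\bar z)\not\equiv0$, and put $v=f_-(z,\varrho)$. Since $L_{ab}v=0$,
\[
Jv_1=\varrho_{\eta_1}\,(v\cdot\eta)+\sum_b\eta_bL_{1b}(v\cdot\eta).
\]
By (\ref{sep}), $Jv_1=B+O(j+3+c)$, where $B$ is a power series with lowest term $z_1P(z)$. Applying $L$ gives $v_1LJ=LB+O(j+3+c)$. Eliminating $v_1$, we get the identity of power series
\[
B\,LJ=J\,LB+O(j+5+c).
\]
The graded ring of $\C[[z,\eta]]/(J)$ is the domain $\C[z,\eta]/(z\cdot\eta)$, so orders modulo $J$ add under multiplication. Modulo $J$, the left side thus has order exactly $j+2+c$, while the right side has order at least $j+5+c$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
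Both $M$ and $M'$ can be formally flattened, so by Lemma \ref{dich} we are in the flat case. Take $\bK$ from Proposition \ref{art} with $k$ large. The map $\bH^{-1}\circ\bK$ has polynomial coefficients, preserves $(r)$, commutes with $\iota$, and is the identity modulo $s^k$. Its formal logarithm is therefore an $\iota$-invariant field
\[
X=b(Z,s)\cdot\p_Z+a(s)\p_s=O(s^k),
\]
with polynomial coefficients and $a$ real, such that $X+\bar b\cdot\p_{\bar Z}$ preserves $(r)$.

An $\iota$-invariant monomial $s^jZ^\alpha$ equals $z^\alpha w^{(j-|\alpha|)/2}$, with an integer exponent. So $f=Xz$ and $g=Xw$ have the form required in Proposition \ref{nopole}. Since $\rho-w=s^2r$, equation (\ref{tan}) holds modulo $(r)$ after the substitution $z=sZ$, $\bar z=s\bar Z$. This substitution, taken modulo $(r)$, is injective on $\mathcal R$, because a nonzero homogeneous element does not vanish identically on $Q$. Thus (\ref{tan}) holds, and $f$ is a formal power series.

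It follows that $K=H\circ\exp(f\cdot\p_z+g\p_w)$ is a formal equivalence from $M$ to $M'$. It agrees with $H$ to an order tending to infinity with $k$. Its lift is $\bK$, which converges. By \S2, $K$ converges.
\end{proof}

\section{Proofs of Theorems \ref{T3} and \ref{T1}}

We now work in the non-flat case. The map $\bH$ comes from a map of $(Z,s)$ alone. To use this fact, we introduce
\[
D=\e^m\p_\e-(1+m\e^{m-1}t)\p_t .
\]
This field is characterized by $DZ=0$, $Ds=0$ and $D\e=\e^m$. Hence $\bH^*D=D$. Extended to the conjugate variables, it satisfies $Dr_1=0$ and $Dr_2=-m\e^{m-1}r_2$, since $r_1$ and $\e^mr_2$ are functions of $Z,s$ and their conjugates. Therefore $[D,\fg]\subset\fg$.

\begin{lemma}\label{fuchs}
If $\fs$ is abelian, then $[D,\fg]\subset\e^{m-1}\fg$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{fuchs}]
Let $\fh_k$ be the Lie algebra of polynomial fields $X=\sum_{j<k}\e^jX_j$ in $x$, taken modulo $\e^k$, such that $X+\bar X$ preserves the ideal $(r)$ of $\C[x,\bar x,\e]/(\e^k)$. The first nonzero coefficient of such a field lies in $\ker\cL=\fs\oplus\R\p_t$, which is abelian. Hence $\ad X$ raises the order in $\e$ on $\fh_k$, and is nilpotent there. By (\ref{r}), $\p_t\in\fh_k$ for $k\le m-1$. We show by induction that $\p_t$ is central in $\fh_k$ for these $k$, the case $k=0$ being trivial.

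Let $X\in\fh_k$. Subtracting a real multiple of $\p_t$, we may assume $X_0=A\in\fs$. The operator $\ad A$ is diagonalizable on polynomial fields. So successive conjugations by maps $\exp(\e^jY)$, with $Y$ polynomial, bring $X$ to the Poincar\'e--Dulac form $A+\e X'$ with $[A,X']=0$. On $\C[x,\bar x,\e]/(\e^k)$, the operator $A+\bar A$ is diagonalizable, $\e(X'+\bar X')$ is nilpotent, and the two commute. A subspace invariant under their sum is thus invariant under each.

Conjugating back, we get $X=X_{\rm ss}+\e X''$ with $X_{\rm ss}\in\fh_k$ conjugate to $A$, and $X''\in\fh_{k-1}$. On $\fh_k$ the operator $\ad X_{\rm ss}$ is both semisimple and nilpotent, so it is zero. In particular $[X_{\rm ss},\p_t]=0$. By induction, $[\e X'',\p_t]=0$ modulo $\e^k$. This proves the claim.

For $X\in\fg$ we conclude that $[D,X]\equiv-[\p_t,X]\equiv0$ modulo $\e^{m-1}$. Since $[D,X]\in\fg$, the lemma follows.
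\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} (I)]
Take a convergent $\bK\equiv\bH$ modulo $\e^m$ from Proposition \ref{art}. Then $B=\bK^*D-D$ is a convergent element of $\fg$, and $B\in\e^m\fg$ because $\bH^*D=D$. Write $\bH=\bK\circ\exp X$ with $X\in\e\fg$. The equation $\bH^*D=D$ reads $e^{\ad X}(D+B)=D$, or
\[
[D,X]=\frac{\ad X}{1-e^{-\ad X}}\,B .
\]
Let $a(\e)$ be the coordinate vector of $X$ in the basis of Lemma \ref{linear}(a). The structure constants of this basis and the coordinates of $B$ converge. By Lemma \ref{fuchs}, dividing the last equation by $\e^{m-1}$ gives
\[
\e\,a'(\e)+C(\e)a(\e)=\e\,W(\e,a(\e)),\qquad a(0)=0,
\]
with $C$ and $W$ analytic near the origin. This is a Briot--Bouquet system, and it is classical that its formal power series solutions converge. (The matrices $jI+C(0)$ have uniformly bounded inverses for large $j$, so the method of majorants applies.) Hence $X$ and $\bH$ converge near $(p,0)$. Setting $t=0$, we see that $(Z',s')$ converges near $(Z_0,0)$. By \S2, $H$ converges.
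\end{proof}

\begin{proof}[Proof of Theorem \ref{T3} (II)]
A non-abelian subalgebra of $\mathfrak u(n)$ contains a subalgebra $\mathfrak k\cong\mathfrak{su}(2)$. So there is a holomorphic representation $\sigma$ of $SL_2(\C)$ on $\C^n$ with $d\sigma(\mathfrak{su}(2))=\mathfrak k\subset\fs$. Extend $\phi$ to a homogeneous polynomial of degree $d$. Multiplying by powers of $|z|^2$, we may take $d\ge k$.

\emph{The manifolds.} Let $c\ge0$, and let $U_c$ be the multivalued solution on $\C\setminus\{0\}$ of
\begin{equation}\label{ode}
w^2U'=(b_0+cw\,b_1)U,\quad U(1)=I,\qquad
b_0=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\quad
b_1=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}
It takes values in $SL_2(\C)$, and its principal branch lies in $SU(2)$ for $w>0$. The matrix $P_c(u,v)=U_c(u+u^2v)U_c(u)^{-1}$ solves
\begin{equation}\label{P}
\p_vP=(1+uv)^{-2}\big(b_0+c(u+u^2v)b_1\big)P,\qquad P(u,0)=I .
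\end{equation}
It therefore extends holomorphically to a neighborhood of $(0,0)$. Define $M_c$ by the parametrization
\[
z=\sigma(P_c(u,v))\,y,\qquad w=u+u^2v,\qquad\text{where } u=|y|^2,\quad v=i\phi(y,\bar y),\quad y\in\C^n .
\]
As $z=y+O(|y|^{d+1})$, this is a real analytic submanifold $w=|z|^2+O(|z|^{d+2})$. On it $\Im w=|z|^4\phi(z,\bar z)+O(|z|^{d+5})$, so it has leading term $\phi$.

\emph{Formal equivalence.} We solve $w^2T'=(b_0+cw\,b_1)T-Tb_0$ by a series $T=\sum T_jw^j$, with $T_0=I$ and all $T_j$ in the quaternion algebra $\R I\oplus\mathfrak{su}(2)$. The equations are
\[
(j-1)T_{j-1}=[b_0,T_j]+c\,b_1T_{j-1},\qquad j\ge1 .
\]
The off-diagonal part of the $j$-th equation determines the off-diagonal part $T_j^{\rm o}$ of $T_j$. The diagonal part of the next equation determines the diagonal part of $T_j$ as $c\,b_1T_j^{\rm o}/j$. The diagonal part of the first equation is trivial. So $T$ exists. Since $b_0,b_1$ have trace zero, $\det T=1$, and $T$ is formally $SU(2)$-valued for real $w$.

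Both $T(u+u^2v)P_0(u,v)$ and $P_c(u,v)T(u)$ solve the differential equation in (\ref{P}) with initial value $T(u)$, so they are equal. Thus $(z,w)\mapsto(\sigma(T(w))z,w)$ sends the point of $M_0$ with parameter $y$ to the point of $M_c$ with parameter $\sigma(T(|y|^2))y$. All $M_c$ are therefore formally equivalent.

\emph{Holomorphic inequivalence.} Let $M_*$ be given by $w=|z|^2+i|z|^4\phi(z,\bar z)$. The map $\Theta_c(z,w)=(\sigma(U_c(w))z,w)$ is biholomorphic on $\Re w>0$, and near the origin it maps $M_*\setminus\{0\}$ onto $M_c\setminus\{0\}$. It carries a linear field $A\in\mathfrak{gl}_n(\C)$ to
\[
X^c_A=\big(\Ad\sigma(U_c(w))A\big)z\cdot\p_z .
\]

Suppose $K=(F,G)$ is a biholomorphism from $(M_c,0)$ to $(M_{c'},0)$, where $2<c,c'<3$. Let $N_\e$ be the family attached to $M_*$, for which $m=d+3$. For small $\e>0$, regard the ball $\Omega$ of Lemma \ref{linear}(b) as an open set in the coordinates $(z,w)$. There $z=O(\e)$ and $w=\e^2+O(\e^{d+4})$, so $U_c(w)=P_c(\e^2,O(\e^d))U_c(\e^2)$ is bounded. By (\ref{lin}), $G\circ\Theta_c=\beta^2\e^2+O(\e^3)$ has positive real part. Thus $\Theta_{c'}^{-1}\circ K\circ\Theta_c$ is defined on all of $\Omega$, and it maps $M_*$ into itself.

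The pullback $\mathfrak a$ of $\mathfrak k$ by this map consists of fields on $\Omega$ tangent to $N_\e$, and so does $\fs$. By Lemma \ref{linear}(b), $\dim(\mathfrak a\cap\fs)\ge2$. But $\mathfrak a\cong\mathfrak{su}(2)$ has no subalgebra of dimension two, so $\mathfrak a\subset\fs$. Consequently, for each nonzero $A'\in\mathfrak k\otimes\C$ there is a nonzero $A\in\mathfrak{gl}_n(\C)$ with
\begin{equation}\label{pull}
K^*X^{c'}_{A'}=X^c_A\qquad\text{on }\Theta_c(\Omega).
\end{equation}

One turn around $w=0$ replaces $U_c$ by $U_cC_c$, with $C_c\in SL_2(\C)$. Computing the trace of $C_c$ from (\ref{ode}) on circles whose radius tends to infinity, we find that it equals the trace of $\exp(2\pi ic\,b_1)$. So $C_c$ has eigenvalues $e^{\pm2\pi c}$. Choose $A'$ to be an eigenvector of $\Ad\sigma(C_{c'})$ with eigenvalue $e^{4\pi c'}$. In a small ball with $\{wG=0\}$ removed, continue (\ref{pull}) along a path to the $w$-axis, once around the origin in that axis, and back. Both $w$ and $G$ wind once along this loop. Hence
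\[
\Ad\sigma(C_c)A=e^{4\pi c'}A .
\]
The eigenvalues of $C_c$ in a holomorphic representation of $SL_2(\C)$ are integer powers of $e^{2\pi c}$. So $2c'/c$ is an integer. Since $4/3<2c'/c<3$, we get $c=c'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For $n=1$, the statement is the combination of the results of \cite{Mos} and \cite{HY2} quoted in \S1.

Let $n=2$. If $M$ can be formally flattened, Theorem \ref{T2} applies. Otherwise $M$ has a leading term $\phi$. A non-abelian subalgebra of $\mathfrak u(2)$ contains $\mathfrak{su}(2)$, and $SU(2)$ is transitive on $S$. As $\phi$ is not constant, $\fs(\phi)$ is abelian, and Theorem \ref{T3} (I) applies.

For $n\ge3$, the function $\phi=|Z_1|^2+|Z_2|^2-2|Z_3|^2$ is reduced and $SU(2)$-invariant, and Theorem \ref{T3} (II) applies.
\end{proof}

\begin{remark}
In $\C^3$, the proof shows that a divergent formal equivalence between submanifolds (\ref{M}) can exist only if they can be flattened. For $n\ge3$, Theorem \ref{T3} is sharp as a condition on the leading term. It does not decide which individual submanifolds with non-abelian $\fs(\phi)$ are determined by their formal class.
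\end{remark}

\begin{thebibliography}{BER2}
\bibitem[Art]{Art} M. Artin, On the solutions of analytic equations, Invent. Math. 5 (1968), 277--291.
\bibitem[BER1]{BER1} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, \emph{Real Submanifolds in Complex Space and Their Mappings}, Princeton University Press, 1999.
\bibitem[BER2]{BER2} M. S. Baouendi, P. Ebenfelt and L. P. Rothschild, Dynamics of the Segre varieties of a real submanifold in complex space, J. Algebraic Geom. 12 (2003), 81--106.
\bibitem[BRZ]{BRZ} M. S. Baouendi, L. P. Rothschild and D. Zaitsev, Equivalences of real submanifolds in complex space, J. Differential Geom. 59 (2001), 301--351.
\bibitem[Bis]{Bis} E. Bishop, Differentiable manifolds in complex Euclidean space, Duke Math. J. 32 (1965), 1--21.
\bibitem[Bur1]{Bur1} V. Burcea, A normal form for a real 2-codimensional submanifold in $\C^{N+1}$ near a CR singularity, Adv. Math. 243 (2013), 262--295.
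\bibitem[Bur2]{Bur2} V. Burcea, CR singularities and generalizations of Moser's theorem I, II, arXiv:1608.00327 and arXiv:1906.05313.
\bibitem[CM]{CM} S. S. Chern and J. K. Moser, Real hypersurfaces in complex manifolds, Acta Math. 133 (1974), 219--271.
\bibitem[FH]{FH} H. Fang and X. Huang, Flattening a non-degenerate CR singular point of real codimension two, Geom. Funct. Anal. 28 (2018), 289--333.
\bibitem[Gon]{Gon} X. Gong, Existence of real analytic surfaces with hyperbolic complex tangent that are formally but not holomorphically equivalent to quadrics, Indiana Univ. Math. J. 53 (2004), 83--95.
\bibitem[GS]{GS} X. Gong and L. Stolovitch, A survey on normal forms of real submanifolds with CR singularity, arXiv:2605.13157.
\bibitem[HK]{HK} X. Huang and S. G. Krantz, On a problem of Moser, Duke Math. J. 78 (1995), 213--228.
\bibitem[HY1]{HY1} X. Huang and W. Yin, A codimension two CR singular submanifold that is formally equivalent to a symmetric quadric, Int. Math. Res. Not. 2009, no. 15, 2789--2828.
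\bibitem[HY2]{HY2} X. Huang and W. Yin, A Bishop surface with a vanishing Bishop invariant, Invent. Math. 176 (2009), 461--520.
\bibitem[HY3]{HY3} X. Huang and W. Yin, Flattening of CR singular points and analyticity of the local hull of holomorphy I, Math. Ann. 365 (2016), 381--399; II, Adv. Math. 308 (2017), 1009--1073. Combined version: arXiv:1210.5146.
\bibitem[KLS]{KLS} I. Kossovskiy, B. Lamel and L. Stolovitch, Equivalence of Cauchy--Riemann manifolds and multisummability theory, arXiv:1612.05020.
\bibitem[KS]{KS} I. Kossovskiy and R. Shafikov, Divergent CR-equivalences and meromorphic differential equations, J. Eur. Math. Soc. 18 (2016), 2785--2819.
\bibitem[Mos]{Mos} J. Moser, Analytic surfaces in $\C^2$ and their local hull of holomorphy, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985), 397--410.
\bibitem[MW]{MW} J. Moser and S. Webster, Normal forms for real surfaces in $\C^2$ near complex tangents and hyperbolic surface transformations, Acta Math. 150 (1983), 255--296.
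\bibitem[Rud]{Rud} W. Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.
\end{thebibliography}

\end{document}
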